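\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\scrF}{\mathscr{F}}
\newcommand{\HF}{\mathbf{HF}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
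\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{graph}

\begin{document}

\title{Morita equivalence from quasi-isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ and $K$ be closed exact Lagrangians in a graded Liouville domain, quasi-isomorphic in the Fukaya category over $\bZ$, or only over $\bF_p$. We prove that:

(a) the Floer homotopy type of the pair is an equivalence between the categories of nilpotent twisted spectral local systems on $K$ and on $L$ ($p$-completed in the second case). In rank one this gives the lifting theorem of Porcelli and Smith, together with uniqueness of the local system. For simply connected Lagrangians it identifies the twisted spectral group rings of $\Omega L$ and $\Omega K$;

(b) even over $\bZ$, the Lagrangians need not be homotopy equivalent. Simply connected framed ones can have different homotopy groups, and unframed ones can have different stable homotopy types.

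We also construct an embedded exact Lagrangian cobordism from a non-simply connected homology sphere to a sphere, which disproves a conjecture of Biran and Cornea.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}

A closed exact Lagrangian defines an object of the Fukaya category, and one would like to know how much of its topology that object remembers. It always remembers the cohomology ring. In a cotangent bundle it remembers the homotopy type \cite{Abo1,Kra}, although by the recent preprint \cite{OAI} it does not remember the Hamiltonian isotopy class. In a Weinstein domain, Kim \cite{Kim} obtains a simple homotopy equivalence, provided that one Lagrangian is homotopy equivalent to the domain and the two fundamental groups are isomorphic.

For general Liouville domains, the strongest results known to us are due to Porcelli and Smith \cite{PS4}. They fix an oriented commutative tangential pair $\Psi$, with Thom spectrum $R_\Psi$, and Lagrangians $L,K$ which are quasi-isomorphic over $\bZ$. Their \emph{lifting theorem} says that if both are $\Psi$-branes, then $(L,\xi)$ and $K$ are isomorphic over $R_\Psi$ for some $\xi\colon L\to BGL_1(R_\Psi)$. A version for cotangent bundles appeared earlier in \cite{ADP}. Their \emph{Gauss map theorem} says that if the domain is polarised and $K$ is a $\Psi$-brane, then the stable Gauss map of $L$ becomes null in $B^2GL_1(R_\Psi)$. They deduce that compatibly framed quasi-isomorphic Lagrangians are stably homotopy equivalent.

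We show that these two theorems are the rank one part of an equivalence of categories, and that this equivalence exists under a weaker hypothesis. The statement one would want next is that $L$ and $K$ are homotopy equivalent. We show that this is false, and we know of no earlier counterexample.

\subsection{Results}

Let $X$ be a graded Liouville domain. Let $L,K\subset X$ be closed connected exact graded Lagrangians, relatively Spin for a common background class. Fix a connective commutative ring spectrum $R$ and a ring $k$, related in one of two ways:
\begin{itemize}
\item[(I)] $k=\pi_0R$;
\item[(II)] $\pi_0R=\bZ$ and $k=\bF_p$.
\end{itemize}
The branes may carry rank one $k$-local systems.

Floer theory over $R$ with local coefficients requires a \emph{splitting} of the index twist (Definition \ref{def:split}). This includes maps $\tau_L\colon L\to B^2GL_1(R)$ and $\tau_K\colon K\to B^2GL_1(R)$. Two $\Psi$-branes have a splitting over $R_\Psi$ with $\tau_L=\tau_K=0$. In a polarised domain, \emph{any} two branes have a splitting over the sphere spectrum $\bS$, given by their Gauss maps.

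A $\tau_L$-twisted local system of $R$-modules is a module over a Thom ring spectrum $\cA_L$, which is $R[\Omega L]$ when $\tau_L=0$. The brane structure gives an augmentation $\cA_L\to k$.

\begin{defn}
An $\cA_L$-module is \emph{nilpotent} if each of its homotopy groups is killed by a power of the kernel of $\pi_0\cA_L\to k$. In case (I), $\cU(L)$ is the $\infty$-category of nilpotent modules. In case (II), it is the $\infty$-category of $p$-complete modules $E$ with $E/p$ nilpotent.

A \emph{lift} of $L$ is a module $\xi$ with $k\otimes_R\xi\simeq k$ whose underlying $R$-module is $R$ in case (I), and $R^\wedge_p$ in case (II).
\end{defn}

If $L$ is simply connected, $\cU(L)$ consists of all modules (respectively, all $p$-complete modules). Lifts always belong to $\cU(L)$. In case (I) a lift trivialises $\tau_L$, and if $\tau_L=0$ the lifts are the maps $L\to BGL_1(R)$ with trivial reduction to $k$. In case (II) the same holds with $R^\wedge_p$ in place of $R$. We write $\HF$ for the Floer spectrum, $p$-completed in case (II).

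\begin{thm}\label{thm:main}
Fix a splitting, and let $\alpha\in HF^0(L,K;k)$ be a quasi-isomorphism.
\begin{enumerate}
\item The Floer homotopy type of $(L,K)$ defines an equivalence $\Phi\colon\cU(K)\to\cU(L)$. It restricts to an equivalence between the lifts of $K$ and the lifts of $L$.
\item For every lift $\zeta$ of $K$ there is a lift $\xi$ of $L$, unique up to equivalence, such that $\alpha$ lifts to $\pi_0\HF((L,\xi),(K,\zeta))$. It is $\xi=\Phi\zeta$.
\item If $L$ and $K$ are simply connected, then $\cA_L\simeq\cA_K$ as associative $R$-algebras (after $p$-completion in case \textup{(II)}).
\end{enumerate}
\end{thm}

\begin{rmk}
Take $k=\bZ$ and $R=R_\Psi$. The existence of $\xi$ in (2) is then the lifting theorem of \cite{PS4}, and the existence of some lift of $L$ is the Gauss map theorem. One difference of model should be noted. We use the Floer spectra of Hedenlund and Oldervoll \cite{HO}, whereas \cite{PS3,PS4} work on the other side of the Pontrjagin--Thom construction, with bordism groups of flow modules. We do not write out a comparison of the two models, and no proof below needs one. In the category of \cite{PS3}, any lift of a quasi-isomorphism is invertible \cite[Remark 4.33]{PS3}.
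\end{rmk}

\begin{rmk}
Case (II) covers pairs for which no integral statement is available. The Clifford and Chekanov tori in the complement of a conic in $\bC^2$ are quasi-isomorphic over $\bF_p$ for odd $p$, with suitable rank one local systems, but not over $\bZ$; cf.\ \cite{PT}.
\end{rmk}

Our second theorem is a partial converse. Bott's map $BO\to\Omega(U/O)$ sends a subspace $\nu\subset\bR^N$ to the loop $e^{i\theta}\nu\oplus\nu^\perp$, $0\le\theta\le\pi$. For a connected finite complex $Y$ it gives an isomorphism $\beta\colon\widetilde{KO}(Y)\to[\Sigma Y,U/O]$.

\begin{thm}\label{thm:real}
Let $Y,Y'$ be simply connected finite complexes. Let $\nu\in\widetilde{KO}(Y)$ and $\nu'\in\widetilde{KO}(Y')$ have equivalent Thom spectra. For every $m\ge2$ and all sufficiently large $n$, there are:
\begin{itemize}
\item an $m$-connected, stably framed Weinstein domain $X$ of dimension $2n$;
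\item closed exact graded Spin Lagrangians $L,K\subset X$, quasi-isomorphic over $\bZ$;
\item $m$-connected maps $L\to\Sigma Y$ and $K\to\Sigma Y'$, along which the stable Gauss maps are pulled back from $\beta(\nu)$ and $\beta(\nu')$.
\end{itemize}
\end{thm}

The third theorem shows that nilpotence cannot be dropped from Theorem \ref{thm:main}.

\begin{thm}\label{thm:cob}
Let $G$ be a finitely presented group with $H_1(G;\bZ)=H_2(G;\bZ)=0$, and let $n\ge13$. There is a Weinstein domain $X^{2n}$ containing a Lagrangian $L$ diffeomorphic to $S^n$ and a Lagrangian homology sphere $K$ with $\pi_1K=G$, which are joined by an embedded exact Lagrangian cobordism. They are quasi-isomorphic over $\bZ$.
\end{thm}

Biran and Cornea conjectured that every exact Lagrangian cobordism is Hamiltonian isotopic to a Lagrangian suspension; see \cite{Sua}. Su\'arez proved that an exact Spin cobordism is an $h$-cobordism if its ends map isomorphically on $\pi_1$. Theorem \ref{thm:cob} disproves the conjecture, and shows that her hypothesis is needed.

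\begin{rmk}
We do not obtain a full converse to Theorem \ref{thm:main}(3). The twisted group ring of $\Omega\Sigma Y$ is the free associative algebra on the unit $\bS\to Y^\nu$, and Theorem \ref{thm:real} treats only equivalences which come from these generators. We do not know whether every equivalence of twisted group rings is realised in a similar range.
\end{rmk}

\subsection{Methods of proof}

The Floer flow category defines a finite $(\cA_L,\cA_K)$-bimodule. Abouzaid's functor to chains on the based loop space \cite{Abo2} shows that, after reduction to $k$, this bimodule has rank one on \emph{both} sides. Induction over Postnikov towers then proves Theorem \ref{thm:main}. This replaces the induction over handles in \cite{PS4}, and it uses no products at the level of spectra. Recognising a rank one local system from its reduction is a familiar step in the case of cotangent bundles \cite{Jin,ADP}.

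For Theorem \ref{thm:real} we find one cobordism carrying two Morse--Bott functions, with critical sets $Y$ and $Y'$. Their graphs close up to Hamiltonian isotopic spheres, each meeting a third sphere cleanly. The two surgeries are cones on the same morphism, but they see $\Sigma Y$ and $\Sigma Y'$ unstably. Related uses of graphs to encode stable homotopy types appear in \cite{LS}.

For Theorem \ref{thm:cob} we perform Quillen's plus construction by Lagrangian surgeries, much as in Haug's antisurgery \cite{Hau}. This creates double points which cancel homologically. We remove them using the gap between Morse numbers and stable Morse numbers, cf.\ \cite{EG,Dam}.

Theorem \ref{thm:main} rests on the foundations recalled in Section \ref{sec:recap}, some of which are preprints. Theorems \ref{thm:real} and \ref{thm:cob} use only classical Floer theory.

\subsection{Sample applications}

\begin{cor}\label{cor:pos}
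Let $X$ be polarised and let $L,K$ be quasi-isomorphic over $\bZ$. Suppose that $K$ has a lift over $\bS$, for instance from a nullhomotopy of its Gauss map. Then the spherical cochain algebras $\bS^L$ and $\bS^K$ are equivalent as associative ring spectra. If $L$ and $K$ are simply connected, so are $\bS[\Omega L]$ and $\bS[\Omega K]$.

If $L$ and $K$ are quasi-isomorphic over $\bF_p$, the same holds after $p$-completion. In particular their mod $p$ cohomology rings are isomorphic compatibly with Steenrod operations.
\end{cor}

\begin{cor}\label{cor:neg}
In all sufficiently large dimensions, each of the following occurs for simply connected Lagrangians $L,K$ in a stably framed Weinstein domain which are quasi-isomorphic over $\bZ$.
\begin{enumerate}
\item Both Gauss maps are null, but $\pi_8L\cong\bZ/2$ and $\pi_8K\cong(\bZ/2)^2$.
\item Both manifolds are stably parallelisable, but they are not stably homotopy equivalent.
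\item The Gauss map of $L$ is null, but that of $K$ is injective on $\pi_5K\cong\bZ$.
\end{enumerate}
\end{cor}

So the stable equivalence of \cite{PS4} cannot be made unstable, and its framing hypothesis cannot be removed. Nor can the Gauss map theorem be improved to the vanishing of the Gauss map. In two situations we get a complete answer.

\begin{cor}\label{cor:iff}
\leavevmode
\begin{enumerate}
\item Simply connected finite complexes $Y,Y'$ are stably equivalent if and only if, for every $m$, there are $\bZ$-quasi-isomorphic framed branes with $m$-connected maps to $\Sigma Y$ and $\Sigma Y'$.
\item Let $n\ge 13$. A group $G$ is the fundamental group of a closed exact Lagrangian which is $\bZ$-quasi-isomorphic to a Lagrangian $S^n$ if and only if $G$ is finitely presented and $H_1(G;\bZ)=H_2(G;\bZ)=0$.
\end{enumerate}
\end{cor}

\section{Applications}

\subsection{Cochains and loop spaces}

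\begin{proof}[Proof of Corollary \ref{cor:pos}]
Let $\zeta$ be a lift of $K$ and put $\xi=\Phi\zeta$. Both are invertible twisted local systems, so $\End(\zeta)=\bS^K$ and $\End(\xi)=\bS^L$. These are equivalent because $\Phi$ is fully faithful. The two lifts trivialise the twists, so the second claim is Theorem \ref{thm:main}(3). The mod $p$ statements follow in the same way from case (II).
\end{proof}

\begin{ex}
This constraint is stronger than stable equivalence. Attach a $7$-cell to $S^3\vee S^3$ along $[\iota_1,\iota_2]\circ\eta$ to obtain $Z$, and put $Z'=S^3\vee S^3\vee S^7$. Let $L$ and $K$ be the boundaries of their regular neighbourhoods in $\bR^{n+1}$, with $n$ large. The attaching map is stably trivial, so $L$ and $K$ are stably equivalent. They also have the same cohomology ring.

The space $\Omega Z'$ is stably a wedge of spheres. In contrast, the Samelson product $S^4\to\Omega Z$ is non-zero in mod $2$ homology and extends over $S^4\cup_\eta e^6$, so $Sq^2\neq0$ on $H^4(\Omega Z;\bF_2)$. The maps $L\to Z$ and $K\to Z'$ are highly connected. Hence $L$ and $K$ are never quasi-isomorphic as framed branes, even over $\bF_2$.
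\end{ex}

\subsection{Homotopy types and Gauss maps}

\begin{proof}[Proof of Corollary \ref{cor:neg}]
We apply Theorem \ref{thm:real} with $m=10$.

(1) Let $\omega$ generate $\pi_7S^3=\bZ/2$. It is stably trivial, since $\pi_4\bS=0$. The Hopf fibration gives
\[
\pi_8S^4=\pi_8S^7\oplus\Sigma\pi_7S^3=(\bZ/2)^2,
\]
so $\Sigma\omega\ne0$; see \cite{Toda}. Take $Y=S^3\cup_\omega e^8$, $Y'=S^3\vee S^8$ and $\nu=\nu'=0$. Then $\pi_8\Sigma Y=\bZ/2$ and $\pi_8\Sigma Y'=(\bZ/2)^2$.

(2) Take $Y=\CP^2$, and let $\nu$ be the reduced class of the Hopf line bundle. Then
\[
Y^\nu=\Sigma^{-2}\Sigma^\infty\CP^3=S^0\cup_\eta e^2\cup_\theta e^4.
\]
Since $Sq^2$ vanishes on $H^4(\CP^3;\bF_2)$, the projection of $\theta$ to the $2$-cell is null. So $\theta$ comes from an element of $\pi_3\bS$. As $J\colon\pi_4BO\to\pi_3\bS$ is onto, there is a bundle $\nu'$ on $Y'=S^2\vee S^4$, equal to the Hopf bundle on $S^2$, with $(Y')^{\nu'}\simeq Y^\nu$.

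Now $Sq^2\colon H^3\to H^5$ is non-zero for $L$ and zero for $K$. Each stable tangent bundle is the real part of the Gauss map, so it is pulled back from a complex with cells in dimensions $0,3,5$. It is trivial because $\pi_3BO=\pi_5BO=0$.

(3) Take $Y=Y'=S^4$ and $\nu=0$, and let $\nu'$ be $24$ times a generator of $\pi_4BO$. Both Thom spectra are $S^0\vee S^4$, and $\beta(\nu')$ has infinite order in $\pi_5(U/O)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
(1) One direction is Theorem \ref{thm:real} with $\nu=\nu'=0$. For the other, take $m>\max(\dim Y,\dim Y')+2$. Then $L\to\Sigma Y$ has a section up to homotopy, and Corollary \ref{cor:pos} gives a stable equivalence $L\simeq K$. The stable composite $\Sigma Y\to L\simeq K\to\Sigma Y'$ is a homology isomorphism.

(2) A Lagrangian which is quasi-isomorphic to a sphere is a homology sphere, so its fundamental group has $H_1=H_2=0$. The converse is Theorem \ref{thm:cob}.
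\end{proof}

\section{Floer theory recap}\label{sec:recap}

\subsection{The Floer bimodule}

Let $P=L\times^h_XK$ be the space of paths from $L$ to $K$, with projections $p_L$ and $p_K$. Index theory gives a map $\tau\colon P\to U/O\to B\Pic(\bS)$, the \emph{index twist}. We use the following results. The first is due to Large \cite{Lar} and Porcelli--Smith \cite{PS1,PS2}, and is put in this form in the appendix of \cite{HO}. The second is the main theorem of \cite{HO}.

\begin{thm}\label{thm:found}
\leavevmode
\begin{enumerate}
\item For generic data, the spaces $\cM_{xy}$ of broken Floer strips form a smooth flow category $\cM$ with finitely many objects, structured over $P\to U/O$.
\item Flow categories structured over an $\infty$-category $\cC\to U/O$ form a stable $\infty$-category. It is equivalent, naturally in $\cC$, to that of twisted presheaves of spectra on $\cC$. A flow category corresponds to a cell module with one free cell for each object. A closed manifold corresponds to the map between cells given by its Pontrjagin--Thom class.
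\end{enumerate}
\end{thm}

\begin{defn}\label{def:split}
A \emph{splitting} over $R$ consists of:
\begin{itemize}
\item maps $\tau_L\colon L\to B^2GL_1(R)$ and $\tau_K\colon K\to B^2GL_1(R)$;
\item a homotopy $R\otimes\tau\simeq p_L^*\tau_L-p_K^*\tau_K$;
\item trivialisations of $k\otimes\tau_L$ and $k\otimes\tau_K$, whose difference is the trivialisation of $k\otimes\tau$ that grades and orients $CF^*(L,K;k)$.
\end{itemize}
Rank one $k$-local systems on the branes are absorbed into these trivialisations.
\end{defn}

\begin{ex}
For $\Psi$-branes, the coherent orientations of \cite{PS3} trivialise $R_\Psi\otimes\tau$, and they induce the classical signs \cite[Theorem 5.13, Proposition 7.25]{PS3}. If $X$ is polarised, the map $P\to U/O$ is the difference of the two stable Gauss maps. The index is additive under direct sums, so the Gauss maps give a splitting over $\bS$, and hence over any $R$. The background class is then $w_2$ of the polarising bundle; cf.\ \cite[Section 6]{PS4}.
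\end{ex}

Let $\cA_L$ be the Thom spectrum of $\Omega\tau_L\colon\Omega L\to BGL_1(R)$. It is a connective associative $R$-algebra, and $k\otimes_R\cA_L\simeq C_*(\Omega L;k)$. Define $\cA_K$ similarly.

Apply Theorem \ref{thm:found}, tensor with $R$, and push forward along $P\to L\times K$. The result is a twisted local system on $L\times K$, that is, an $(\cA_L,\cA_K)$-bimodule $M_0$. For lifts $\xi$ and $\zeta$, the Floer spectrum is
\[
\HF((L,\xi),(K,\zeta))=\xi^{-1}\otimes_{\cA_L}M_0\otimes_{\cA_K}\zeta .
\]
Let $M$ be the fibrewise tensor product of $M_0$ with the sphere bundle $S^{TL}$. Like $M_0$, it is built from finitely many shifts of $\cA_L\otimes_R\cA_K^{op}$. Atiyah duality on $L$ gives
\begin{equation}\label{eq:hom}
\HF((L,\xi),(K,\zeta))\simeq\Hom_{\cA_L}(\xi,\,M\otimes_{\cA_K}\zeta).
\end{equation}
In case (II) the tensor products in these two formulae are $p$-completed.

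\subsection{Cobordisms and caps}

We use the theorem of Biran and Cornea \cite{BC1,BC2} in the following form.

\begin{thm}\label{thm:BC}
Let $V\subset X\times T^*\bR$ be an embedded exact graded Spin Lagrangian cobordism with closed ends. If it has two ends, they are quasi-isomorphic in $\scrF(X;\bZ)$ up to shift. If it has three, suitable shifts of them form an exact triangle, in an order determined by the cyclic order of the ends.
\end{thm}

The original papers work over $\bZ/2$. The proof compares the modules $N\mapsto CF^*(N\times\gamma,V)$ for Hamiltonian isotopic curves $\gamma$, and the Spin structure supplies the signs. See also \cite{Bos}; the integral form is used in \cite[Section 1.3]{PS2}.

Let $N$ be a compact $n$-manifold whose boundary is identified with a Legendrian $\Lambda\subset S^*S^n$. Attach to a disc bundle $D^*S^n$ one Weinstein handle for each handle of $(N,\partial N)$; see \cite{EGL}. This gives a Weinstein domain homotopy equivalent to $S^n\cup_\Lambda N$. A Lagrangian which equals the cone on $\Lambda$ outside the disc bundle closes up by adding $N$. We call this \emph{capping off}. The radius of the disc bundle will always be chosen last, and large.

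Finally, let $H$ be a function on a manifold and let $c\subset T^*\bR$ be a curve, with coordinates $(t,z)$. Put
\[
H^*c=\{(x,z\,dH_x):(H(x),z)\in c\}.
\]
This is an immersed Lagrangian if the vertical tangents of $c$ lie over regular values of $H$. A vertical ray in $c$ contributes a conormal cone.

\section{Lifting quasi-isomorphisms}

\subsection{Reduction to chains}

Choose chains $m_{xy}$ on the spaces $\cM_{xy}$ which represent the relative fundamental classes and satisfy
\begin{equation}\label{eq:MC}
\partial m_{xy}=\sum_z\pm\, m_{xz}\times m_{zy}.
\end{equation}
Evaluation along $L$ turns these into a twisted complex over $C_*(\Omega L;k)$, the \emph{Barraud--Cornea complex}. Up to isomorphism it does not depend on the choice of chains \cite{BaC,BDHO}.

\begin{lem}\label{lem:lin}
The module $M_0\otimes_{\cA_K}k$ is the Barraud--Cornea complex over $C_*(\Omega L;k)$. Likewise $k\otimes_{\cA_L}M_0$ is the Barraud--Cornea complex over $C_*(\Omega K;k)$.
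\end{lem}

\begin{proof}
The flow category $\cM$ is tautologically structured over itself. By naturality in Theorem \ref{thm:found}, $M_0$ is pushed forward from the corresponding cell module. Tensor that module with $k$ and use the orientations. The result is a twisted complex over the dg category $C_*(\cM;k)$, with one generator for each object. It is therefore given by chains $m_{xy}$ of degree $\dim\cM_{xy}$ satisfying \eqref{eq:MC}.

We check by induction on dimension that these represent the relative fundamental classes. On a component of $\cM_{xy}$ with non-empty boundary this follows from \eqref{eq:MC}, since a top-degree relative class is determined by its boundary. A closed component $N$ contributes its Pontrjagin--Thom class as a summand of the attaching map of the cell $x$, modulo the cells below $y$. The Hurewicz image of that class is $[N]$.
\end{proof}

\begin{lem}\label{lem:rank}
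If $L$ and $K$ are quasi-isomorphic over $k$, then $M\otimes_{\cA_K}k\simeq k$ and $k\otimes_{\cA_L}M\simeq k$, with the actions given by the augmentations.
\end{lem}

\begin{proof}
Abouzaid \cite{Abo2} constructs an $A_\infty$-functor from the Fukaya category of $X$ to twisted complexes over $C_*(\Omega L)$. Its value on $K$ is the Barraud--Cornea complex. Its value on a small push-off of $L$ is the corresponding Morse complex. The latter computes the homology of the based path space of $L$ \cite{BaC,BDHO}, so it is a shift of $k$.

The functor preserves quasi-isomorphisms, and $L$ is oriented. So by Lemma \ref{lem:lin}, $M\otimes_{\cA_K}k$ is a shift of $k$. Reversing the symplectic form exchanges the two sides of a strip, and the same argument shows that $k\otimes_{\cA_L}M$ is a shift of $k$.

By Lemma \ref{lem:lin} and Poincar\'e duality, $CF^*(L,K;k)$ is the cochain complex of $L$ with coefficients in $M\otimes_{\cA_K}k$. Its lowest cohomology is in degree zero, so the first shift is zero. Then $k\otimes_{\cA_L}M\otimes_{\cA_K}k$ is $C_*(L;k)$. It is also $C_*(K;k)$ moved by the second shift, which must therefore be zero.
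\end{proof}

\begin{rmk}
The full loop space is needed here. We do not use the classification of evaluation local systems in \cite[Section 5]{PS4}, which appears to require a stronger definition than the one given there. Over $S^3$, the flow category with objects in degrees $0$ and $3$ and no morphisms has the same $0$-truncation as the Morse flow category. Its Barraud--Cornea complex, however, is free of rank two. Lemma \ref{lem:rank} supplies the stronger property.
\end{rmk}

\subsection{The equivalence}

Consider the adjoint functors $\Phi=M\otimes_{\cA_K}-$ and $\Phi^!=\Hom_{\cA_L}(M,-)$.

\begin{prop}\label{prop:nil}
If $L$ and $K$ are quasi-isomorphic over $k$, then $\Phi$ and $\Phi^!$ restrict to inverse $t$-exact equivalences between the nilpotent modules over $\cA_K$ and over $\cA_L$.
\end{prop}

\begin{proof}
\emph{Modules over $k$.} Let $E$ be a discrete $k$-module, regarded as a module over either algebra by the augmentation. By Lemma \ref{lem:rank},
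\[
\Phi E=(M\otimes_{\cA_K}k)\otimes_kE\simeq E,\qquad
\Phi^!E=\Hom_k(k\otimes_{\cA_L}M,E)\simeq E,
\]
naturally in $E$. On discrete $k$-modules the unit and counit are thus endomorphisms of the identity functor, that is, elements of $k$. By the triangle identity their product is $1$. So both are isomorphisms.

\emph{Bounded modules.} A nilpotent module with finitely many non-zero homotopy groups is a finite extension of shifts of discrete $k$-modules. Hence both functors preserve such modules and are $t$-exact on them, and the unit and counit are equivalences there.

\emph{General modules.} Since $M$ is finite, $\Phi E$ is a finite extension of shifts of $\cA_L\otimes_RE$. Similarly $\Phi^!E$ is a finite extension of shifts of $\Hom_R(\cA_K,E)$. The algebras are connective. So there is a constant $b$ such that $\Phi$ sends modules in degrees $\ge j$ to degrees $\ge j-b$, and $\Phi^!$ sends modules in degrees $\le j$ to degrees $\le j+b$.

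Let $E$ be nilpotent. If $E$ is bounded below, then $\pi_i\Phi E=\pi_i\Phi(E_{\le j})$ for large $j$, and this is $\Phi(\pi_iE)$. In general $E$ is the colimit of its connective covers, and $\Phi$ preserves colimits. So $\pi_i\Phi E=\Phi(\pi_iE)$ always.

Dually, if $E$ is bounded above, then $\pi_i\Phi^!E=\pi_i\Phi^!(E_{\ge-j})=\Phi^!(\pi_iE)$ for large $j$. In general $E$ is the limit of its Postnikov tower. The functor $\Phi^!$ preserves this limit, and the resulting towers of homotopy groups are eventually constant. So $\pi_i\Phi^!E=\Phi^!(\pi_iE)$ always.

Both functors therefore preserve nilpotence and are $t$-exact on nilpotent modules. On $\pi_i$, the unit and counit of $E$ are those of $\pi_iE$, which are isomorphisms.
\end{proof}

\begin{lem}\label{lem:nak}
Let $B$ be a connective associative $R$-algebra with $\pi_0B=\pi_0R$, and let $E$ be a $B$-module with $k\otimes_BE\simeq k$. In case \textup{(I)}, if $E$ is bounded below, then $E\simeq B$. In case \textup{(II)}, if $E$ is $p$-complete and $E/p$ is bounded below, then $E\simeq B^\wedge_p$.
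\end{lem}

\begin{proof}
The functor $\pi_0B\otimes_B-$ preserves the lowest homotopy group of a bounded below module. In case (I), $E$ is therefore connective with $\pi_0E=k$. A generator gives a map $B\to E$. Its cofibre is bounded below and has zero reduction, so it vanishes.

In case (II) we have $\bZ\otimes_B(E/p)\simeq\bF_p$, so $E/p$ is connective with $\pi_0=\bF_p$. The tower $\pi_0(E/p^j)$ is surjective and $E=\lim E/p^j$, so a generator lifts to $\pi_0E$. As before, the resulting map $B\to E$ is an equivalence mod $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) In case (I) the equivalence is Proposition \ref{prop:nil}. In case (II), replace $\Phi$ by its $p$-completion, which is left adjoint to $\Phi^!$ on $p$-complete modules. Both functors commute with reduction mod $p$, and this reduction detects equivalences. So the proposition again gives $\cU(K)\simeq\cU(L)$.

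If $\zeta$ is a lift of $K$, then $k\otimes_R\Phi\zeta=\Phi(k)=k$. By Lemma \ref{lem:nak}, $\Phi\zeta$ is a lift of $L$.

Conversely, let $\xi$ be a lift of $L$ and put $\zeta=\Phi^!\xi$. Then $\zeta$, respectively $\zeta/p$, is connective and nilpotent. Filtering $\pi_0R$ by its skeleta as an $R$-module shows that $k\otimes_R\zeta$ is nilpotent too. Its image under $\Phi$ is $k\otimes_R\xi=k$, so it equals $k$. By Lemma \ref{lem:nak}, $\zeta$ is a lift.

(2) By \eqref{eq:hom}, a class in $\pi_0\HF((L,\xi),(K,\zeta))$ is a map $\xi\to\Phi\zeta$. Its image in $HF^0(L,K;k)=H^0(L;k)$ is its reduction $k\to k$. The class $\alpha$ generates this rank one module. So a map lifting $\alpha$ is an equivalence, which proves uniqueness. If $\xi=\Phi\zeta$, the identity lifts some generator. Every unit of $k$ lifts to $\pi_0R$, respectively to $\bZ_p$, so $\alpha$ lifts as well.

(3) Here $\pi_0\cA_L=\pi_0R$. By Lemmas \ref{lem:rank} and \ref{lem:nak}, $\Phi(\cA_K)=M$ is free of rank one over $\cA_L$. Since $\cA_K\in\cU(K)$ and $\Phi$ is fully faithful, the endomorphism algebras of the two free modules agree. In case (II), complete everything at $p$.
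\end{proof}

\begin{rmk}
The ring over which a local system has rank one need not be commutative. Let $B$ be as in Lemma \ref{lem:nak}, and let $\zeta$ be a twisted local system of free rank one right $B$-modules on $K$, with reduction $k$. The proof of (1) shows that $\Phi\zeta$ is such a local system on $L$.
\end{rmk}

\section{Realising stable equivalences}

In this section we prove Theorem \ref{thm:real}.

\subsection{Reduction to manifolds}

We may assume that $Y$ and $Y'$ are closed simply connected manifolds. To see this, choose a compact manifold $N_Y\simeq Y$ of large dimension $e$ whose reduced tangent bundle is $-2\nu$. A disc bundle over a Euclidean regular neighbourhood of $Y$ will do.

The double $\widehat Y=\partial(N_Y\times[0,1])$ maps to $Y$ by an $(e-\dim Y)$-connected map. It retracts onto one copy of $N_Y$, and the quotient by that copy is $N_Y/\partial N_Y$. Writing $D$ for the Spanier--Whitehead dual, Atiyah duality gives
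\[
\widehat Y^{\,\nu}\simeq Y^\nu\vee D\bigl(Y^{-TN_Y-\nu}\bigr)\simeq Y^\nu\vee\Sigma^eD(Y^\nu).
\]
Using the same $e$ for $Y'$, we find that the two doubles again have equivalent Thom spectra. We replace $Y$ and $Y'$ by them.

\subsection{Two functions on one cobordism}

\begin{lem}\label{lem:MB}
For all large $n$ there are an $m$-connected codimension zero submanifold $W\subset S^n$ and functions $f,f'\colon W\to[-1,1]$ such that:
\begin{enumerate}
\item $f=f'$ near $\partial W$, and for each function $\partial W$ is the union of the regular levels $\pm1$;
\item both are Morse--Bott, with critical sets $Y$ and $Y'$ at level $0$, and their negative normal bundles are stably $\nu$ and $\nu'$.
\end{enumerate}
\end{lem}

\begin{proof}
Represent $\nu$ and $\nu'$ by vector bundles $\nu_0\oplus\bR$ and $\nu_0'\oplus\bR$ of the same large rank $i$. By Freudenthal's theorem, the Thom spaces of $\nu_0$ and $\nu_0'$ are homotopy equivalent to one finite complex $T$. Take $n$ large compared with $m$, $i$ and the dimensions of $Y$, $Y'$ and $T$. Let $N\subset\bR^n$ be a regular neighbourhood of $T$.

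The sphere bundle $S(\nu)$ has a section $s$, and $S(\nu)/s(Y)\simeq T$. By general position, the quotient map is represented by an embedding $S(\nu)\to\partial N$. Since $N$ is parallelisable, its normal bundle is stably inverse to the pullback of $TY\oplus\nu$. The rank of the normal bundle exceeds $\dim S(\nu)$, so it is the pullback of a bundle $\nu^+$ on $Y$.

Add a collar to $N$ and attach the Morse--Bott handle $D(\nu)\times_YD(\nu^+)$ along this embedding. The result is homotopy equivalent to $D(\nu)/s(Y)$, which is contractible. It has a spine of high codimension, so its boundary is simply connected. By the $h$-cobordism theorem it is a disc $D^n$.

The cobordism $W=D^n\setminus\operatorname{int}N$ therefore carries a Morse--Bott function $f$ with critical set $Y$ and negative bundle $\nu$. It is $m$-connected by general position. The same construction for $Y'$ gives the complement of a regular neighbourhood of another copy of $T$ in $D^n$. The two copies are ambient isotopic, and regular neighbourhoods are unique, so the two cobordisms are diffeomorphic. By uniqueness of collars we may arrange $f=f'$ near the boundary. Finally, include $D^n$ in $S^n$.
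\end{proof}

\subsection{The Weinstein domain}

Let $A\subset T^*S^n$ be the zero-section. Choose a smooth curve $c\subset T^*\bR$ consisting of the rays $\{t=\pm1,\ z\ge2\}$ and of a graph $z=\kappa'(t)$ over $(-1,1)$. We require $\kappa'>0$, with $\kappa'=1$ near $0$.

The Lagrangians $f^*c$ and $(f')^*c$ are embedded, and at infinity they equal the same conormal cone over $\partial W$. Cap off with the closure of $S^n\setminus W$. We obtain a Weinstein domain $X$ containing three Lagrangian spheres: $A$, and the closures $B$ and $B'$ of $f^*c$ and $(f')^*c$.

Over the interior of $W$, the spheres $B$ and $B'$ are the graphs of $d(\kappa\circ f)$ and $d(\kappa\circ f')$. These functions differ by one with compact support, so $B$ and $B'$ are Hamiltonian isotopic. The intersections $A\cap B=Y$ and $A\cap B'=Y'$ are clean.

The domain $X$ is homotopy equivalent to the homotopy pushout $A\cup_WB$, so it is $m$-connected. Over $W$, scaling the graph gives a homotopy from $TB$ to $TA$ through Lagrangian subbundles. Under this homotopy the standard stable framings of $A=S^n$ and $B=S^n$ agree. Their complexifications thus glue to a stable framing of $X$. The Gauss maps of $A$, $B$ and $B'$ are then null, and over $W$ the nullhomotopies are given by scaling.

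\subsection{The surgeries}

Identify a neighbourhood of $Y$ in $W$ with a disc bundle in $E=\nu^+\oplus\nu$, so that $f(q)=\frac12\langle Sq,q\rangle$, where $S=1$ on $\nu^+$ and $S=-1$ on $\nu$. The fibrewise map $\sigma(q,p)=(q+Sp,p)$ on $E\otimes\bC$ commutes with the structure group. It therefore defines a symplectomorphism of $T^*E$ near $Y$. This fixes $A$ and takes the conormal bundle of $Y$ to $B$.

Let $\gamma\subset\bC\setminus0$ be a small smoothing of the corner $\bR_+\cup i\bR_+$, inside the first quadrant. The surgery $L=A\#_YB$ replaces neighbourhoods of $Y$ in $A$ and $B$ by the neck
\[
\{\sigma(\gamma(t)v):v\in S(E)\}.
\]
Define $K=A\#_{Y'}B'$ in the same way. Both are closed embedded Lagrangians.

Collapsing the two complements of the neck, and projecting $S(E)\to Y$, gives a map $L\to\Sigma Y$. Let $r=n-\dim Y$. The complements are $(r-2)$-connected and the projection is $(r-1)$-connected, so this map is $m$-connected for large $n$. In particular $L$ is $2$-connected. Hence it is exact, and it has a brane structure which is unique up to shift. The same applies to $K\to\Sigma Y'$.

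\begin{lem}
The stable Gauss map of $L$ is pulled back from $\beta(\nu)$, and that of $K$ from $\beta(\nu')$.
\end{lem}

\begin{proof}
The Gauss map is already trivialised away from the neck. On the neck, the tangent plane is
\[
TY\oplus\sigma\bigl(\gamma'(t)\bR v\oplus\gamma(t)v^\perp\bigr).
\]
Stabilise by the line $\gamma(t)\bR\subset\bC$. The same formula then makes sense for $v\in S(E\oplus\bR)$, and we move $v$ to the north pole. This homotopy is constant at the ends of the neck, where $\gamma$ and $\gamma'$ are parallel. Summands depending only on $t$ do not affect the homotopy class, since they factor through an interval.

We are left with the path $\sigma(e^{i\theta}E)$, $0\le\theta\le\pi/2$, followed by the scaling of the graph of $S$ to zero. On a line in $\nu^+$ or in $\nu$, the first path is spanned by $(\cos\theta\pm\sin\theta,\sin\theta)$. On $\nu^+$ it is never vertical, so the loop contracts through graphs. On $\nu$ it crosses the vertical once, so the loop is a half-turn. These deformations are scalar on each summand, and so they are defined globally over $Y$. The result is $\beta(\nu)$. The argument for $K$ is identical.
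\end{proof}

\subsection{The quasi-isomorphism}

The trace of the surgery is an embedded Lagrangian cobordism with ends $A$, $B$ and $L$, homotopy equivalent to $A\cup_YB$ \cite[Section 6]{MW}. It is $2$-connected because $Y$ is simply connected, so it is exact, graded and Spin. By Theorem \ref{thm:BC}, after regrading,
\[
L\simeq\Cone(u),\qquad u\in HF^0(A,B;\bZ).
\]
(If the ordering convention gives a morphism from $B$ to $A$, exchange their roles below, for both surgeries.) The intersection $Y$ is clean, connected and simply connected. So $HF^*(A,B)\cong H^{*-d}(Y)$ for some $d$ and any coefficients \cite{Poz}.

\begin{lem}\label{lem:cone}
We have $d=0$, and $u$ generates $HF^0(A,B;\bZ)\cong\bZ$.
\end{lem}

\begin{proof}
Work over a field. Since $L$ is connected, $HF^{\le0}(L,L)$ is spanned by the identity. Hence $L$ is indecomposable, so $u\ne0$ and $d\le0$. By duality, $HF^*(B,A)$ lies in degrees at least $n-d-\dim Y\ge2$.

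The endomorphism complex of $\Cone(u)$ contains $\Hom(A[1],B)$ as a subcomplex. The quotient is filtered by $\End(A)$, $\End(B)$ and $\Hom(B,A[1])$, none of which has cohomology in negative degrees.

Suppose that $d<0$. The lowest class of $\Hom(A[1],B)$ has degree $d+1\le0$, and so it survives to a non-zero element of $HF^{\le0}(L,L)$. This element factors as $L\to A[1]\to B\to L$, so its square is zero. That is a contradiction.

Thus $d=0$. Since $u$ is non-zero modulo every prime, it is a generator.
\end{proof}

In the same way, $K$ is the cone on a generator of the lowest non-zero group of $HF^*(A,B';\bZ)$. The Hamiltonian isotopy from $B$ to $B'$ identifies this generator with $\pm u$. After regrading $K$, we conclude that $L\simeq K$ in $\scrF(X;\bZ)$. This proves Theorem \ref{thm:real}.

\section{An exact cobordism}

In this section we prove Theorem \ref{thm:cob}.

\subsection{Stable cancellation}

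Let $Q(y)=|y_+|^2-|y_-|^2$ on $\bR^6=\bR^3\times\bR^3$. The next lemma is a standard type of statement in stable Morse theory \cite{EG,Dam}. The level sets of $h$ are allowed to have non-trivial fundamental group.

\begin{lem}\label{lem:cancel}
Let $h\colon W\to\bR$ be a proper Morse function with finitely many critical points, on a simply connected manifold. Suppose that $H_*(W,\{h\le-a\};\bZ)=0$ for large $a$. Then there is a compactly supported function $\phi$ on $W\times\bR^6$ such that $h+Q+\phi$ has no critical points.
\end{lem}

\begin{proof}
Choose $a$ so that the critical values of $h$ lie in $(-a,a)$, and put $g=h+Q$. Take a gradient-like field for $h$ along which $h$ grows at unit speed outside a compact set, and add the gradient of $Q$. The sum is complete, and $g$ grows along it at a rate bounded below away from the critical points.

The level $g^{-1}(-a)$ is diffeomorphic to $\bR^3\times\Sigma$, where
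\[
\Sigma=\{(x,y_-):|y_-|^2=h(x)+a\}.
\]
The manifold $\Sigma$ is exhausted by the compact pieces
\[
\bigl(h^{-1}[-a,b]\times S^2\bigr)\cup\bigl(h^{-1}(-a)\times D^3\bigr),\qquad b\ge a,
\]
which are simply connected by van Kampen's theorem. The descending manifolds meet $g^{-1}(-a)$ in a compact set. We may therefore choose a compact simply connected domain $D\subset g^{-1}(-a)$ containing this set in its interior.

Remove from $g^{-1}[-a,a]$ all trajectories through $g^{-1}(-a)\setminus D$. What remains is a compact cobordism $C$ on $D$, with product sides, containing all the critical points. Their indices lie between $3$ and $\dim C-3$. Hence $C$ and its upper boundary are simply connected.

The groups $H_*(C,D)$ are the Morse homology of $h$ shifted by $3$, so they vanish. By the $h$-cobordism theorem relative to the sides \cite{Mil}, $C$ carries a function without critical points which equals $g$ near $\partial C$.
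\end{proof}

\subsection{Set-up}

Since $H_1(G)=H_2(G)=0$, we can attach $3$-cells to a presentation complex to obtain a finite acyclic $3$-complex $Z$ with $\pi_1Z=G$. Embed $Z$ in $\bR^{n-6}$, which is possible as $n-6\ge7$. Let $W$ be the complement of a closed regular neighbourhood. It is simply connected by general position. By Alexander duality its homology relative to a large sphere vanishes.

Choose a proper Morse function $h\colon W\to\bR$ with finitely many critical points, which equals $-|x|^2$ near infinity and tends to $+\infty$ at the regular neighbourhood. Lemma \ref{lem:cancel} gives a compactly supported $\phi$ such that $2h+Q+\phi$ has no critical points.

Subtract a constant from $h$, so that its critical points and the projection of $\supp\phi$ lie in $W_0=\{h<0\}$. Then alter $h$ on $\{h>3\}$ so that it extends smoothly to $\bR^{n-6}$, still with values greater than $3$ there. For $0\le t\le3$, the set $\{h\ge t\}$ is now a regular neighbourhood of $Z$. On $\bR^n\subset S^n$ define
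\[
F(x,y)=h(x)-|y|^2,\qquad (x,y)\in\bR^{n-6}\times\bR^6.
\]
It has no critical values in $[0,3]$. The set $\{F\ge1\}$ is a regular neighbourhood of $Z$, and $\{F\ge-b\}$ is a smooth disc for large $b$.

Let $\Gamma_\pm$ be the graphs of $\pm dF$ over $\{F\le3/2\}$. Over $\{3/2\le F\le2\}$, bend them out to the two conormal cones of $\{F=2\}$. Cap off each cone with a copy of $\{F\ge2\}$. This defines a Weinstein domain $X$ with $H^2(X;\bZ)=H^2(X;\bZ/2)=0$, so $X$ is graded. We keep the notation $\Gamma_\pm$ for the capped sheets. They meet only at the critical points of $F$ in $W_0\times\{0\}$.

Over $W_0\times\bR^6$ we have $\Gamma_\pm=\gr(\pm dh)\times P_\pm$, where $P_\pm\subset T^*\bR^6$ are transverse Lagrangian planes. The linear symplectic group is transitive on such pairs. Combine a linear map with translation by $dh$ to obtain a symplectomorphism $\Xi$ of $T^*W_0\times T^*\bR^6$ with
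\[
\Xi(\Gamma_-)=\text{zero-section},\qquad\Xi(\Gamma_+)=\gr d(2h+Q).
\]
Choose a compact set $\cK\subset T^*W_0\times T^*\bR^6$ whose interior contains $\Gamma_+\cap\Gamma_-$ and the sets
\[
\Xi^{-1}\bigl(\gr d(2h+Q+\lambda\phi)|_{\supp\phi}\bigr),\qquad 0\le\lambda\le1.
\]

\subsection{An immersed cobordism}

Let $c\subset T^*\bR$ be a smooth embedded curve which equals $\{t=z^2\}$ near the origin and $\{z=\pm1\}$ for $t\ge1/4$. Over $t>0$ it should consist of two graphs, one positive and one negative.

Choose $\chi\colon\bR\to[0,1]$ with $\chi(s)=0$ for $s\le1$ and $\chi(s)=1$ for $s\ge2$. Then choose a smooth function $\rho\colon\bR\to\bR$ such that:
\begin{enumerate}
\item $\rho=-1$ for $s\le0$, $\rho'>0$ on $(0,3)$, and $\rho$ is constant for $s\ge3$;
\item $F+\rho(1)>1/4$ on the projection of $\cK$ to $\bR^n$;
\item $2\rho'>|\chi'|\max|\phi|$ on $[1,2]$;
\item $\{F\ge-\rho(3)\}$ is a disc, and $-\rho(3)$ is a regular value of $F$.
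\end{enumerate}
These conditions are compatible, since $\rho$ may grow as fast as we like.

Define $V_0\subset X\times T^*\bR$ over $\{F\le3/2\}\times\bR$ by
\[
V_0=(F+\rho)^*c=\{(w,z\,dF_w;\ s,z\rho'(s)):(F(w)+\rho(s),z)\in c\}.
\]
Where $F\ge5/4$ we have $z=\pm1$, so there $V_0$ consists of the two sheets $\Gamma_\pm\times\gr(\pm d\rho)$. We continue it by this formula over the bends and the caps.

By (1) and (4), zero is a regular value of $F+\rho$. So $V_0$ is an immersed Lagrangian. Its double points occur where $dF=0$ and $\rho'=0$. For $s\le0$ it lies over $\{F\ge1\}$, where the two sheets are disjoint. All double points therefore have $s\ge3$ and lie in $\cK\times T^*\bR$.

The domain of $V_0$ is the double of $O=\{F+\rho\ge0\}\subset\bR^n\times\bR$. The region $O$ is contractible. Its boundary is homotopy equivalent to $\{-\rho(3)\le F\le1\}$, which is a simply connected homology $(n-1)$-sphere. Hence the domain of $V_0$ is homotopy equivalent to $S^n$.

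The end $s\le0$ is $K\times(-\infty,0]$, where $K$ is the double of $\{F\ge1\}$. Thus $K$ is an embedded homology sphere with $\pi_1K=G$. The domain of the end $s\ge3$ is modelled on the double of a disc, which is $S^n$.

\subsection{Removing the double points}

By (2), the part of $V_0$ in $\cK\times T^*[1,\infty)$ lies in the two sheets $\Gamma_\pm\times\gr(\pm d\rho)$. In the coordinates $\Xi\times\mathrm{id}$, these are the graphs of the differentials of
\[
2h+Q+\rho\qquad\text{and}\qquad-\rho .
\]
Replace the first function by $2h+Q+\rho+\chi\phi$, and call the resulting immersed Lagrangian $V$. The change takes place inside $\cK\times T^*[1,\infty)$.

A double point of $V$ would now be a critical point, with $s\ge1$, of
\[
2h+Q+\chi(s)\phi+2\rho(s).
\]
For $1\le s\le2$ the $s$-derivative of this function is positive, by (3). For $s\ge2$ it has no critical points in the remaining variables, by the choice of $\phi$. Hence $V$ is embedded.

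For $s\ge3$, the Lagrangian $V$ is a cylinder on an embedded Lagrangian sphere $L$. Since $V\simeq S^n$, it is exact, graded and Spin. Theorem \ref{thm:BC} shows that $L$ and $K$ are quasi-isomorphic over $\bZ$. This completes the proof of Theorem \ref{thm:cob}.

\end{document}
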